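\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Complexity of generic atoroidal Seifert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Martelli and Petronio gave an explicit upper bound for Matveev's complexity of
Seifert manifolds, and conjectured it to be sharp outside a special family.
We prove that it is the exact value for almost all atoroidal Seifert manifolds:
among those for which their formula gives $n$, the proportion having complexity
$n$ tends to $1$. This follows from a criterion involving the Euler number, the
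continued fractions of the Seifert invariants, and a prime divisor of the order
of the first homology group. We also determine the complexity of every marking
of the product of a pair of pants and a circle.
\end{abstract}

\tableofcontents

\section*{Introduction}

The complexity $c(M)$ of a closed orientable irreducible $3$-manifold is, with
three exceptions, the least number of tetrahedra needed to triangulate
it~\cite{Mat}. In~\cite{MP} Martelli and Petronio computed upper approximations
$c_3\geqslant c_9\geqslant c$ on geometric manifolds. They conjectured that
$c_9=c$ on all Seifert manifolds outside an explicit family $\mathcal M^*$.
This paper concerns the atoroidal case, that of fibrations over $S^2$ with three
exceptional fibres, where there is usually no essential surface to cut along.
We prove the conjecture for a set of these manifolds of density one.

The closest earlier work is by Jaco, Rubinstein, Spreer and
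Tillmann~\cite{JRST}, building on~\cite{JRT1,JRT2}. Using the $\Z_2$-Thurston
norm they found the complexity of $\big(S^2,(p_1,1),(p_2,1),(p_3,1),t\big)$ when
$t=1$ and all $p_i\geqslant3$ are odd, and when $t=-1$ and all $p_i\geqslant4$
are even. Exact values are also known for some families of elliptic manifolds,
most recently for the lens spaces $L(3n,1)$, by Hobkirk and Spreer~\cite{HS}.
For arbitrary Seifert invariants, complexity is known up to a multiplicative
constant for elliptic manifolds~\cite{LP} and for Seifert manifolds with
boundary~\cite{Ja}.

Our argument has three steps. First, from a triangulation and a homomorphism
$H_1(M)\to\Z_\ell$ we build a knot with a small rational Seifert surface. A
theorem of Ni and Wu~\cite{NW1} compares this surface with the Heegaard Floer
correction terms of $M$. Averaging over all homomorphisms gives the conjectured
value up to an additive constant. Second, the error term in this inequality
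shows that a minimal triangulation consists of a bounded number of layered
pieces, and that three of them surround the exceptional fibres. Third, we remove
these three pieces and treat what is left exactly, by a count modulo $2$.

The surface from which the first step starts is a folded surface in the sense of
Turaev~\cite{Tu}. Canonical folded surfaces in triangulations were studied by
Hobkirk~\cite{Ho} and used in~\cite{HS}, and correction terms were applied to
complexity in~\cite{NW2}. The third step adapts the edge colourings
of~\cite{JRT1,JRT2}, and takes from~\cite{JRST} the idea of compensating for
edges of degree three by compressions.

Section~\ref{s:statements} collects the statements. Section~\ref{s:skeleta}
contains preliminaries on skeleta. Sections~\ref{s:d} and~\ref{s:knots} prove the
two halves of the averaged inequality. Sections~\ref{s:tori} and~\ref{s:pants}
deal with marked manifolds, Section~\ref{s:closed} with closed ones, and
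Section~\ref{s:count} with density.

\section{Exact values of complexity}\label{s:statements}

\paragraph{Seifert parameters}
All $3$-manifolds are compact, connected and orientable. With the normalization
of~\cite{MP}, we consider
\begin{equation}\label{e:M}
M=\big(S^2,(p_1,q_1),(p_2,q_2),(p_3,q_3),t\big),\qquad p_i>q_i>0,\quad t\geqslant-1.
\end{equation}
The Euler number is $e(M)=t+\sum q_i/p_i$. If it is non-zero then
$|H_1(M)|=|e(M)|\,p_1p_2p_3$.

Starting from a coprime pair $(p,q)$, subtract the smaller entry from the larger
one until $(1,1)$ is reached. Let $|p,q|$ be the number of steps, and let
$E(p,q)$ be the set of all entries met, including $p$ and $q$. Put
$$\kappa(M)=|p_1,q_1|+|p_2,q_2|+|p_3,q_3|+t+1.$$
By~\cite[Proposition 4.15]{MP} we have $c(M)\leqslant\kappa(M)$, and
$c_3(M)=\kappa(M)$ with four small exceptions.

\paragraph{Closed manifolds}
Our main result is the following.

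\begin{teo}\label{t:density}
Among the manifolds $M$ of the form~\eqref{e:M} with $\kappa(M)=n$, the
proportion of those with $c(M)=c_9(M)=n$ tends to $1$ as $n\to\infty$.
\end{teo}

Asymptotically one half of these manifolds have $t=-1$. The theorem is deduced
from a criterion that applies to individual manifolds.

\begin{teo}\label{t:criterion}
For every $\varepsilon>0$ there is a number $A$ such that $c(M)=\kappa(M)$
whenever $M$ is as in~\eqref{e:M} and:
\begin{itemize}
\item[(a)] $\varepsilon\leqslant|e(M)|\leqslant1/\varepsilon$;
\item[(b)] the continued fraction of each $p_i/q_i$ has at least $A$ terms;
\item[(c)] $|H_1(M)|$ has a prime divisor $\ell\geqslant2^{\varepsilon\kappa(M)}$
which divides no element of the sets $E(p_i,q_i)$.
\end{itemize}
\end{teo}

The last requirement in (c) is automatic if $\ell>\max p_i$.

\paragraph{Marked manifolds}
We use the language of~\cite{MP}. A \emph{marking} of a torus is a $\theta$-graph
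with complement a disc, or equivalently a triangle of the Farey tessellation. The
number of flips between two markings is $d(\theta,\theta')$. For a slope
$\alpha$, the number $d(\alpha,\theta)$ is one less than the number of flips
needed to reach a marking containing $\alpha$. The complexity of a manifold $Y$
with marked boundary is the least number of vertices of a \emph{skeleton}, that
is, of a simple polyhedron $P$ which meets $\partial Y$ in the markings and for
which $Y\setminus(P\cup\partial Y)$ is a ball. The bricks $B_2$, $B_3$, $B_4$
have complexity $0$, $1$, $3$. They are markings of the solid torus, of
$T^2\times I$, and of $D_2\times S^1$, where $D_2$ is the pair of pants.

Two exact results on marked manifolds enter the proof of
Theorem~\ref{t:criterion}. The first contains~\cite[Conjecture 4.3]{MP}.

\begin{teo}\label{t:tori}
A solid torus with meridian $\mu$ and marking $\theta\not\ni\mu$ has complexity
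$d(\mu,\theta)$. If this number is positive, every minimal skeleton is dual to a
layered solid torus. The product $T^2\times I$ marked by $\theta,\theta'$ has
complexity $d(\theta,\theta')$.
\end{teo}

\begin{teo}\label{t:pants}
If $X$ is $D_2\times S^1$ with any marking, then $c(X)=c_3(X)$.
\end{teo}

The common value is given in~\eqref{e:pants} below.

\paragraph{What is not proved}
We do not obtain the conjecture for all atoroidal Seifert manifolds. Our
inequality needs a large first homology group, so it says nothing about integer
homology spheres. Condition (b) excludes the family $\mathcal M^*$. The number
$A$ comes from a compactness argument and is not explicit.

\section{Minimal skeleta}\label{s:skeleta}

\paragraph{Dual triangulations}
Let $Y$ be irreducible, closed or with marked boundary, and let $P$ be a minimal
skeleton with $n>0$ vertices. If $Y$ is closed we assume $n\geqslant4$. We use
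the following facts from~\cite{Mat,MP9}. The polyhedron $P$ is standard and has
$n+1+b$ faces, where $b$ is the number of boundary tori. No embedded interior
face has three or fewer vertices. Moreover, any simple polyhedron with the right
boundary which cuts $Y$ into balls has at least $n$ vertices.

The vertices, singular edges and faces of $P$ are dual to \emph{tetrahedra},
\emph{triangles} and \emph{edges}. Each edge is a loop through the complementary
ball, and its \emph{degree} is the number of corners of the dual face. We denote
by $G$ the singular graph, whose \emph{nodes} are the tetrahedra and whose
\emph{arcs} are the triangles. Each boundary torus counts as one more node, of
valence two.

Since no interior edge has degree one, a loop of $G$ gives the one-tetrahedron
solid torus. Its edges wind $1,2,3$ times around the core and occur $3,2,1$ times
in the tetrahedron. A \emph{layered solid torus} is obtained from it by
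successive flips, never on the edge of largest winding number. If it has $k$
tetrahedra then it has $k-1$ interior edges and three boundary edges, and it
corresponds to the assembling of $B_2$ with $k$ copies of $B_3$.

\begin{lemma}\label{l:degree}
Every interior edge has degree at least three. An edge of degree three is the
interior edge, of winding number two, of a layered solid torus with two
tetrahedra. Distinct such solid tori have no tetrahedron in common.
\end{lemma}

\begin{proof}
A face with at most three corners is not embedded, so its boundary runs along a
loop of $G$. The three edges of that tetrahedron all meet the other two
triangles, so the face has a further corner elsewhere. It is therefore dual to
the edge of winding number two, and the further corner is a flip on this edge. If
two such solid tori overlapped, $Y$ would be closed with $n\leqslant3$.
\end{proof}

\paragraph{Frontier surfaces}
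Let $C$ be a connected subgraph of $G$. Add to $C$ the faces whose boundary it
contains, and let $\Gamma$ be the frontier of a regular neighbourhood of the
result in $P$. This is a trivalent graph, with a vertex on each half-arc leaving
$C$. Thicken $\Gamma$ transversely to $P$, and cap off the boundary circles by
disjoint discs in the complementary ball. We get a closed orientable surface
$\Sigma_C$ with $\Sigma_C\cap P=\Gamma$. It has a triangulation dual to $\Gamma$,
made of copies of the triangles leaving $C$.

\begin{lemma}\label{l:sphere}
If a component $\Sigma$ of $\Sigma_C$ is a sphere with $2s$ triangles, where
$s\leqslant2$, then the ball it bounds contains at most $s-1$ vertices of $P$.
\end{lemma}

\begin{proof}
Some component of $\Sigma\setminus\Gamma$ is incident to at least $s+1$ distinct
vertices of $\Gamma$. Replace the part of $P$ in the ball by $\Sigma$ minus this
component. The complement still consists of balls, and at most $s-1$ vertices
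have been created.
\end{proof}

A \emph{$2$-cut} is a pair of arcs which disconnects $G$.

\begin{cor}\label{c:cuts}
The frontier of a side of a $2$-cut is a torus meeting $P$ in a marking, and it
splits $P$ into two skeleta with the least possible number of vertices. Distinct
$2$-cuts have no arc in common.
\end{cor}

\begin{proof}
A closed orientable surface with two triangles is a sphere or a one-vertex torus,
so the first assertion follows from Lemma~\ref{l:sphere}. It means that the three
faces entering a side along one arc leave it along the other arc, in the opposite
cyclic order. Two $2$-cuts with a common arc would divide $G$ into three
cyclically arranged parts. Each part would reverse the cyclic order, and so would
the union of two of them, which is absurd.
\end{proof}

\section{Correction terms of Seifert manifolds}\label{s:d}

\paragraph{The function $N$ and its average}
Let $Y$ be a rational homology sphere. A homomorphism $\varphi:H_1(Y)\to\Q/\Z$ is
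given by linking with a class $u$. In terms of the Heegaard Floer correction
terms, we put
$$N(\varphi)=\max_{\mathfrak s}\big|d(Y,\mathfrak s+u)-d(Y,\mathfrak s)\big|.$$
Ni and Wu~\cite[Theorem 1.1]{NW1} proved that if a knot in the class $\pm u$ has
a connected rational Seifert surface $F$ whose boundary wraps $\ell$ times around
it, then
\begin{equation}\label{e:NW}
N(\varphi)\leqslant1-\chi(F)/\ell.
\end{equation}
Summing over components, we see that this also holds for a disconnected $F$
without closed components.

Let $\|x\|$ be the distance from $x$ to $\Z$, and let $Q(x)=\|x\|(1-\|x\|)$. For
a prime $\ell\geqslant5$ we regard $\Z_\ell$ as a subgroup of $\R/\Z$. Given a
non-zero $\varphi:H_1(Y)\to\Z_\ell$ and a quantity $U$ depending on $\varphi$, we
set
$$\av U=\frac{\ell}{\ell^2-1}\sum_{k=1}^{\ell-1}U(k\varphi).$$
If $x,y$ are non-zero values of $\varphi$ and $x\neq\pm y$, then
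\begin{equation}\label{e:av}
\av{\|x\|}=\tfrac14,\qquad
\av{Q(x)}=\av{\min(\|x\|,\|y\|)}=\big\langle\,\big|\|x\|-\|y\|\big|\,\big\rangle=\tfrac16 .
\end{equation}
The first two values are direct sums. The others follow from the identity
$$\min(\|x\|,\|y\|)=Q(x)+Q(y)-\tfrac12Q(x+y)-\tfrac12Q(x-y).$$

\paragraph{Linear lattices}
For a characteristic covector $K$ of a positive definite lattice $\Lambda$, let
$\mu(K)$ be the least value of $|K'|^2$ for $K'\in K+2\Lambda$. Suppose that $Y$
bounds a negative definite linear or star-shaped plumbing with lattice
$-\Lambda$, all weights except that of the centre being at most $-2$. Then the
spin$^c$ structures are the classes $K+2\Lambda$, and the correction terms are
$(\operatorname{rk}\Lambda-\mu(K))/4$, by~\cite[Corollary 1.5]{OS}.

Write $p/q=b_k-1/(b_{k-1}-\cdots-1/b_1)$ with $b_j\geqslant2$. Define $w_0=0$,
$w_1=1$ and $w_{j+1}=b_jw_j-w_{j-1}$, so that $w_k=q$ and $w_{k+1}=p$. The
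subtractive algorithm passes through all the pairs $\{w_j,w_{j+1}-w_j\}$ with
$1\leqslant j\leqslant k$. So these numbers lie in $E(p,q)$, and counting steps
gives $|p,q|=\sum(b_j-1)$.

Take a path with vertices $1,\dots,k$, and join each vertex $j$ to an additional
root by as many edges as are needed to give it valence $b_j$. This graph has
$S=|p,q|+1$ edges. The coboundaries $v_1,\dots,v_k\in\Z^S$ of its non-root
vertices span the linear lattice $\Lambda$ with weights $b_j$, as a primitive
sublattice. The orthogonal complement consists of the circulations. Up to sign,
the coordinates of $\sum y_jv_j$ are the numbers $y_j$ on the root edges and
$y_{j+1}-y_j$ on the others.

A subscript $\Lambda$ denotes orthogonal projection. If $\xi\in\{\pm1\}^S$ then
$\mu(\xi_\Lambda)=|\xi_\Lambda|^2$, since $|\xi+2\lambda|\geqslant|\xi|$ for all
$\lambda\in\Lambda$. This description of short covectors is used systematically
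in~\cite{Gr}.

\begin{lemma}\label{l:lattice}
For $u\in\Lambda^*$ with coordinates $u_1,\dots,u_S$ there are
$\xi,\xi'\in\{\pm1\}^S$ such that $\xi_\Lambda-\xi'_\Lambda\in2u+2\Lambda$ and
$|\xi_\Lambda|^2-|\xi'_\Lambda|^2=4\sum_aQ(u_a)$.
\end{lemma}

\begin{proof}
Write $u=g_\Lambda$ with $g\in\Z^S$. Taking fractional parts of the coefficients
of the $v_j$, we find $y\in u+\Lambda$ with all $|y_a|<1$. By the integrality
theorem for flows, there is a circulation $z$ which differs from $g-u$ by an
integral one and has all $|z_a|<1$. Then $v=y+z$ is integral, with coordinates in
$\{0,\pm1\}$, and $v_\Lambda=y$. Where $v_a\neq0$, it has the sign of $y_a$.

Let $s_a=0$ where $v_a\neq0$. Elsewhere let $s_a=\pm1$, with $s_ay_a=|y_a|$. Put
$\xi=s+v$ and $\xi'=s-v$. A quarter of the difference in the statement is
$$s\cdot y=\sum|y_a|-v\cdot y=\sum\big(|y_a|-y_a^2\big)=\sum Q(u_a).\qedhere$$
\end{proof}

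The covector dual to $v_k$ is $\omega=\sum(w_j/p)v_j$, and $|\omega|^2<1$. The
absolute values of its coordinates add up to $1$ on the root edges and to less
than $1$ on the others, so $\|\omega\|_1\leqslant2$. Moreover $\omega$ is a
positive combination, without cancellation, of the vectors
$\lambda_j=v_j+\dots+v_k$, whose coordinates are $0,\pm1$. If $K$ is shortest in
its class then $|K\cdot\lambda_j|\leqslant|\lambda_j|^2=\|\lambda_j\|_1$, whence
$|K\cdot\omega|\leqslant2$. For every characteristic $K$ it follows that
\begin{equation}\label{e:lip}
|\mu(K+2\omega)-\mu(K)|\leqslant12 .
\end{equation}

\begin{prop}\label{p:lower}
Let $\ell\geqslant5$ be prime.
\begin{enumerate}
\item For the lens space $L(\ell,q)$ we have $\av N\geqslant(|\ell,q|+1)/6$.
\item Let $M$ be as in~\eqref{e:M}, with $\eta=|e(M)|\neq0$. Suppose that $\ell$
divides $|H_1(M)|$ but no element of the $E(p_i,q_i)$. Then $H^1(M;\Z_\ell)$ has
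dimension one, and
$$\av N\geqslant\frac16\sum_i\big(|p_i,q_i|+1\big)-30\,(\eta+1/\eta).$$
\end{enumerate}
\end{prop}

\begin{proof}
If $u=\sum y_jv_j\in\Lambda^*$ then $y_j\equiv w_jy_1$ modulo $1$. So in the
first case, for $u\notin\Lambda$, all coordinates of $u$ are non-zero elements of
$\Z_\ell$. Now apply Lemma~\ref{l:lattice} and~\eqref{e:av}.

In the second case one orientation of $M$ bounds a negative definite star-shaped
plumbing. Its lattice is spanned by three linear lattices $\Lambda_i$, associated
to $p_i/q_i$ or $p_i/(p_i-q_i)$, and by a central vector
$v_0=\nu-\omega_1-\omega_2-\omega_3$. Here $\nu$ is orthogonal to the $\Lambda_i$
and $|\nu|^2=\eta$. Replacing $q$ by $p-q$ changes neither $|p,q|$ nor $E(p,q)$.

Represent a class of order $\ell$ by $u=y_0v_0+\sum y_{ij}v_{ij}$, with
$|y_0|\leqslant1/2$. Modulo $1$ we have $y_{ij}\equiv w_{ij}y_{i1}$ and
$y_0\equiv p_iy_{i1}$. Hence the class is determined by $y_0$, which gives the
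dimension. Also, every coordinate of $\sum_jy_{ij}v_{ij}$ is a non-zero element
of $\Z_\ell$. Let $R$ be the sum of the values of $Q$ on all these coordinates,
so that $\av R=\sum(|p_i,q_i|+1)/6$.

The projection of $u$ to $\Lambda_i^*$ is $\sum_jy_{ij}v_{ij}-y_0\omega_i$, and
$\|y_0\omega_i\|_1\leqslant1$. After changing $u$ by elements of the $\Lambda_i$,
Lemma~\ref{l:lattice} gives shortest covectors $K_i,K_i'$ such that
$2u=\sum(K_i-K_i')+2y_0\nu$ and $\sum(|K_i|^2-|K_i'|^2)\geqslant4(R-3)$.

Choose $x$ with $|x|\leqslant1/\eta$ such that $K=\sum K_i+x\nu$ is
characteristic. By~\eqref{e:lip},
$$\mu(K)\geqslant\sum|K_i|^2+\min_{j\in\Z}\big(\eta(x+2j)^2-36|j|\big)
\geqslant\sum|K_i|^2-99/\eta .$$
On the other hand $\mu(K-2u)\leqslant\sum|K_i'|^2+\eta(1+1/\eta)^2$. Therefore
$N\geqslant R-30(\eta+1/\eta)$, and we take the average.
\end{proof}

\section{Knots carried by a triangulation}\label{s:knots}

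In this section $Y$ is a rational homology sphere with a one-vertex triangulation
having $n$ tetrahedra, hence $n+1$ edges. We fix a prime $\ell\geqslant5$ such
that $H^1(Y;\Z_\ell)$ has dimension one, and a generator $\varphi$ of this group.

\paragraph{Phases}
The class $\varphi$ assigns to the vertices of each simplex $\sigma$ \emph{phases}
in $\Z_\ell\subset\R/\Z$, well defined up to a common translation. Their
differences are the \emph{labels} of the edges. Let $m(\sigma)$ be the length of
the shortest arc containing the phases, or $1/2$ if this length exceeds $1/2$.

For a triangle, $m$ is half the sum of the values of $m$ on its edges. For a
tetrahedron $T$, the value $m(T)$ is the largest value on its triangles, and it is
attained by at least two of them. With $f$ ranging over triangles and $e$ over
edges, we put
$$s(T)=\sum_{f\subset T}m(f)=\sum_{e\subset T}m(e),\qquad g(T)=\tfrac12s(T)-m(T).$$
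Finally, let $b(h)$ be the number of components of the subgraph of $G$ formed by
the nodes and arcs with $m>h$.

\begin{lemma}\label{l:knot}
$\displaystyle N(\varphi)\leqslant\sum_Tg(T)+2\int_0^{1/2}b(h)\,dh-\sum_em(e)$.
\end{lemma}

\begin{proof}
Map each simplex affinely to $\mathbb C$, sending a vertex of phase $x$ to
$\exp(2\pi ix)$. These maps agree up to multiplication by $\ell$-th roots of
unity. Since $\ell$ is odd, the preimage $L$ of $0$ misses the edges. It is a link
which meets exactly the simplices with $m=1/2$, and it meets each such tetrahedron
in one segment.

Let $F$ be the preimage of the $\ell$ rays lying halfway between consecutive roots
of unity, co-oriented by the argument. It is a surface with $\ell$ pages along
$L$, and modulo $\ell$ it is dual to $\varphi$. So $\varphi$ is given, up to sign,
by linking with $L$; in particular $L\neq\emptyset$. All intersections of $F$ with
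a given edge have the same sign, and edges are loops. A closed component of $F$
would thus be non-separating, so there is none. A simplex missing $L$ contains
$\ell m$ cells of $F$. The triangles and the tetrahedra meeting $L$ are equal in
number, and each contains $\ell$ cells. Hence
$$-\chi(F)/\ell=-\sum_em(e)+\sum_fm(f)-\sum_Tm(T).$$

We now make $L$ connected. In a tetrahedron $T$ missing $L$, the surface is a
stack of $\ell m(T)$ parallel polygons. Punch a small hole through the stack, let
the boundaries of the holes converge to a single circle, and add $\ell-\ell m(T)$
small discs bounded by this circle. Add the circle to $L$. This changes
$-\chi/\ell$ by $2m(T)-1$, an expression which vanishes for the tetrahedra that
already met $L$. Now every tetrahedron contains one strand of $L$.

Let $f$ be a triangle missing $L$. The $a=\ell m(f)$ sheets crossing $f$ are
consecutive pages of the strand on either side, and they run parallel from one
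strand to the other. Push a finger of one strand along these sheets until it is
close to the other, and reconnect the strands coherently. In a small ball the
surface consisted of $a$ discs between the strands and $\ell-a$ discs outside each
of them. We replace these, keeping the arcs on the boundary of the ball, by
$\ell-a$ discs between the new strands and $a$ discs outside each. This changes
$-\chi/\ell$ by $1-2m(f)\geqslant0$.

The fingers for different triangles can be taken disjoint. In a punctured polygon
they go from the puncture to different sides. In a tetrahedron meeting the
original link, the pages are convex polygons with one side on $L$, and the two
triangles missing $L$ occur in the same order along all the pages meeting both.

Go through the arcs of a spanning tree $H$ of $G$, performing this move whenever
the two strands lie on different components. The result is a knot homologous to
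$L$, and no closed component of the surface is created. By~\eqref{e:NW},
$$N(\varphi)\leqslant\sum_fm(f)+\sum_Tm(T)-\sum_em(e)-2\sum_{f\in H}m(f).$$
For a tree of maximal weight, the greedy algorithm gives
$\sum_{f\in H}m(f)=\sum_Tm(T)-\int b$. Since $\sum_fm(f)=\frac12\sum_Ts(T)$, the
lemma follows.
\end{proof}

\paragraph{Islands and pieces}
The following notions are unchanged when $\varphi$ is replaced by a non-zero
multiple. An edge is \emph{trivial} if its label is zero, and a simplex is
\emph{degenerate} if it has a trivial edge. A degenerate tetrahedron has type
$211$, $22$, $31$ or $4$, according to the multiplicities of its phases. We denote
the numbers of these by $n_{211},n_{22},n_{31},n_4$, and their sum by $n_d$.

A non-degenerate tetrahedron is a \emph{parallelogram} if its phases can be
numbered so that $v_0+v_1=v_2+v_3$. The edges $01$ and $23$ are then uniquely
determined, and we call them the \emph{diagonals}. The two triangles containing a
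diagonal are \emph{twins}; they have the same labels up to sign. The other
non-degenerate tetrahedra are \emph{generic}, and their opposite edges never have
the same label up to sign. Let $n_p$ and $n_g$ be the numbers of parallelograms
and of generic tetrahedra.

The non-degenerate triangles span a subgraph of $G$, whose components we call
\emph{islands}. Its nodes are the non-degenerate tetrahedra, with valence four,
and those of type $211$, with valence two. An island is \emph{small} if it
contains at most two tetrahedra of type $211$.

Split each parallelogram into two bivalent nodes, one for each pair of twins. The
islands fall into \emph{pieces}. Let $\mathcal L$ be the graph having the pieces
as vertices and the parallelograms as edges, and let $\beta$ be its first Betti
number.

\begin{prop}\label{p:upper}
Suppose that every trivial edge has degree at least four, apart from at most
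$n_4/2$ of degree three. Choose one island, and let $r$ be the number of small
islands different from it. Then
$$\av N\leqslant\frac{n+3}6-\frac{n_g+n_d+\beta}{96}+\frac r4 .$$
\end{prop}

The hypothesis holds whenever Lemma~\ref{l:degree} applies to the trivial edges.
Indeed, if the edge of winding number two of a layered solid torus is trivial,
then all its edges are.

\begin{proof}
For a piece $W$, define $b_W(h)$ in the same way as $b(h)$, giving a bivalent node
the common value of $m$ on its two arcs.

\emph{Claim 1. If $W$ contains $a$ generic tetrahedra, then}
$$\Big\langle\sum_{T\in W\text{ generic}}g(T)+2\int b_W\Big\rangle\leqslant\frac{3a}8+\frac34 .$$
If $a=0$ then $W$ is a circle on which $m$ is constant, and the left-hand side is
$2\av{m(f)}=3/4$. Otherwise we ignore the bivalent nodes and view $W$ as a
$4$-valent graph.

This graph has no loop and no cut node. To see this, note that each unsigned label
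occurs an even number of times on the four triangles of a tetrahedron. A loop or a
cut node would therefore give two triangles $012$ and $013$ of a generic
tetrahedron on whose six sides each unsigned label occurs an even number of times.
Opposite edges have different unsigned labels. So either $2v_2=v_0+v_1=2v_3$ or
$2v_0=v_2+v_3=2v_1$, and both are impossible.

By~\cite{LEC} the nodes can then be ordered so that all but the first have an
earlier neighbour, and all but the last have a later one. Let $m^-(T)$ and
$m^+(T)$ be the largest values of $m$ on the arcs from $T$ to earlier and to later
nodes, or $0$ if there are no such arcs. Each component counted by $b_W(h)$ has a
first and a last node. Hence the quantity to be averaged is at most $\sum_Tz(T)$,
where
$$z(T)=g(T)+\big(m(T)-m^-(T)\big)+\big(m(T)-m^+(T)\big).$$

For the first and the last node $z=s/2$, with average $3/4$. If $T$ has exactly
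one earlier or exactly one later arc $f$, then $z=s/2-m(f)$, with average $3/8$.

In the remaining case, consider the absolute differences $D,D',D''$ of $m$ on the
three pairs of opposite edges, where $D$ refers to the pair containing the edge
common to the two earlier triangles. Write the values of $m$ on the four triangles
as $m(T)$, $m(T)$, $m(T)-x$, $m(T)-y$. Then $g=(s-x-y)/4$, and the three
differences are $x+y$, $|x-y|$, $|x-y|$. If the last two triangles are both earlier
or both later, then $D=x+y$ and $z-g=\min(x,y)$. Otherwise $D=|x-y|$ and $z=g$. In
both cases
$$z=\tfrac14(s+D-D'-D''),$$
which has average $1/3$ by~\eqref{e:av}. This proves the claim.

\emph{Claim 2. The triangles having a non-trivial edge span a connected subgraph
of $G$.} All the triangles around a non-trivial edge lie in one component of this
subgraph. Keeping the labels in one component and setting the others to zero thus
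gives a cocycle. Since there is only one vertex, two components would give
independent classes in $H^1(Y;\Z_\ell)$.

\emph{Conclusion.} Let $k$ be the number of islands; it is positive because
$L\neq\emptyset$. There are $\pi=n_p-\beta+k$ pieces. For a parallelogram, $g$ is
the smaller of the values of $m$ on its two pairs of twins. These have labels
$x,y,x+y$ and $x,y,x-y$, so $\av g=1/3$ by~\eqref{e:av}. Regluing the $\pi-k$
parallelograms of a spanning forest of $\mathcal L$ lowers $\int b$ by $g$ each
time, and regluing the others does not raise it.

Along a path of degenerate triangles with a non-trivial edge, passing through
tetrahedra of types $22$ and $31$, the function $m$ is constant, with average
$1/4$. By Claim 2 all such triangles and tetrahedra are joined to islands by paths
of this kind, so adding them does not raise $b$. Also by Claim 2, some $k-1$ of
these paths join the islands as a tree, and each lowers $\av{\int b}$ by $1/4$.
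Finally $\av g$ equals $1/4$, $1/4$, $1/8$, $0$ for the types $211$, $22$, $31$,
$4$.

If $E_0$ is the number of trivial edges, Lemma~\ref{l:knot} now gives
$$\av N\leqslant\frac{3n_g}8+\frac{3\pi}4+\frac{n_p}3-\frac{2(\pi-k)}3-\frac{k-1}2
+\frac{n_{211}+n_{22}}4+\frac{n_{31}}8-\frac{n+1-E_0}4 ,$$
that is,
$$48\Big(\frac{n+3}6-\av N\Big)\geqslant2n_g+4\beta+8n_d+6n_{31}+12n_4-12(k-1)-12E_0 .$$
We have $k-1\leqslant n_{211}/3+r$. Counting trivial edges in tetrahedra gives
$4E_0\leqslant n_{211}+2n_{22}+3n_{31}+6n_4+n_4/2$. The right-hand side is
therefore at least $2n_g+4\beta+n_{211}+2n_{22}+5n_{31}+n_4/2-12r$.
\end{proof}

\section{Complexity of marked solid tori}\label{s:tori}

\paragraph{Small islands and rows of parallelograms}
We keep the notation of Section~\ref{s:knots}, and we assume that every loop of
$G$ gives the one-tetrahedron solid torus. Such a tetrahedron has phases
$0,x,2x,3x$, so it is not of type $211$. Hence, if there are at least two islands,
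each of them contains at least two tetrahedra.

\begin{lemma}\label{l:cap}
Let $C$ be a small island and let $\Sigma$ be a torus component of $\Sigma_C$.
Then $\varphi$ is non-zero on $H_1(\Sigma)$. Moreover there is a slope $\gamma$ on
$\Sigma$, homotopic to a product of trivial edges, with the following property. If
one side of $\Sigma$ is replaced by a solid torus with meridian $\gamma$, then the
part of the spine on the other side extends, with at most one new vertex, to a
simple polyhedron whose complement consists of balls.
\end{lemma}

\begin{proof}
The torus has two or four triangles, hence one or two vertices. Each triangle has
one trivial edge. The two triangles along a trivial edge come from a tetrahedron
of type $211$, so they display three distinct phases. If $\varphi$ vanished on
$H_1(\Sigma)$, the phase would be a function on the vertices of $\Sigma$, which is
impossible.

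The edges of $\Gamma\cap\Sigma$ dual to non-trivial edges form disjoint circles.
Their complement is a neighbourhood of the graph $J$ formed by the vertices and
the trivial edges of $\Sigma$. Since $\varphi\neq0$, one of the circles is
essential, and we call it $\gamma$. Cap off all the circles by disjoint discs in
the new solid torus. They cut it into balls, one for each component of $J$.

If each component of $J$ has one vertex, then each ball is attached to the other
side along one disc of $\Sigma\setminus\Gamma$, and we are done. Otherwise $J$ is
connected, with two vertices and two edges, so there is just one circle and one
ball. We divide this ball by a wall separating the two discs of
$\Sigma\setminus\Gamma$. The wall is bounded by the edges of $\Gamma$ between these
discs and by at most one chord on each side of the meridian disc. The chords cross
at most once, and this is the only possible new vertex.
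\end{proof}

A \emph{row} is a sequence of distinct parallelograms in which any two consecutive
ones share two triangles that are twins in both.

\begin{lemma}\label{l:row}
The tetrahedra of a row are glued as in a sequence of flips on a torus with two
triangles, each flip exchanging the diagonals of a parallelogram.
\end{lemma}

\begin{proof}
The symmetry $(01)(23)$ of a parallelogram exchanges twins and negates phases up
to translation. In a flip it is the identification of the two triangles given by
the elliptic involution of the torus. So we must check that two consecutive
parallelograms induce the same identification of their common triangles. This
holds because a $3$-element subset of $\Z_\ell$ is not invariant under a non-zero
translation.
\end{proof}

Within a row, the two copies of an edge of the torus are identified if this edge
is created or removed by one of the flips. Otherwise they need not be.

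\begin{proof}[Proof of Theorem~\ref{t:tori}]
Let $V$ be the marked solid torus. We know that $c(V)\leqslant d(\mu,\theta)$, and
by~\cite{MP9} we may assume that $c(V)>0$. Let $P_V$ be a minimal skeleton.

Write the slopes of $\theta$ as $x,y,x+y$, with positive winding numbers
$a,b,a+b$. By Dirichlet's theorem we can choose a large $j$ such that the winding
number $\ell=j(a+b)+a$ of $\alpha=j(x+y)+x$ is a prime exceeding the winding
numbers of all edges dual to $P_V$. Attach to $V$ the layered solid torus with
meridian $\alpha$. We get a one-vertex triangulation of a lens space $L(\ell,q)$
with $n=c(V)+d(\alpha,\theta)$ tetrahedra. Since $\theta$ lies between $\mu$ and
$\alpha$ in the Farey tessellation,
$$d(\mu,\theta)+d(\alpha,\theta)=|\ell,q|-2 .$$
The added solid torus has no trivial edges, so it lies in one island $C_0$. The
trivial edges are interior to $V$ and have winding number zero.

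Suppose that $C\neq C_0$ is a small island. The surface $\Sigma_C$ can be taken in
$V$, and one of its components $\Sigma$ separates $C$ from $\partial V$. By
Lemma~\ref{l:sphere} it is a torus. By Lemma~\ref{l:cap} it does not lie in a
ball, so it bounds a solid torus $U\subset V$, which contains $C$, and
$H_1(U)\to H_1(V)$ is injective. The slope $\gamma$ has winding number zero, so it
is the meridian of $U$. Lemma~\ref{l:cap} then replaces at least two vertices of
$P_V$ by at most one, a contradiction.

Thus $r=0$, and Propositions~\ref{p:lower} and~\ref{p:upper} give
$$|\ell,q|+1\leqslant n+3-(n_g+n_d+\beta)/16 .$$
It follows that $c(V)=d(\mu,\theta)$ and $n_g=n_d=\beta=0$. So all pieces are
circles and $\mathcal L$ is a tree. A circle through three or more parallelograms
would give two $2$-cuts of $P_V$ with a common arc. Hence $G$ is a row with a loop
at each end. By Lemmas~\ref{l:row} and~\ref{l:degree}, $P_V$ is dual to a layered
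solid torus.

Finally, attach $B_2$ to $T^2\times I$ along $\theta$, in such a way that $\theta$
lies between the meridian and $\theta'$. The resulting solid torus has complexity
$d(\theta,\theta')$, and the last assertion follows.
\end{proof}

\section{Complexity of marked $D_2\times S^1$}\label{s:pants}

\paragraph{The upper bound}
Let $X=D_2\times S^1$ be marked by $\theta_1,\theta_2,\theta_3$. Let $h$ be the
fibre and let $x_i$ be the oriented boundary curves of $D_2$. On the $i$-th torus
we denote the slope $ah+bx_i$ by $a/b$. Among the markings containing $\infty$,
let $\{k_i,k_i+1,\infty\}$ be the nearest to $\theta_i$, and let $d_i$ be its
distance from $\theta_i$. Let $\tau$ be the distance from $k_1+k_2+k_3$ to
$\{-1,-2\}$.

The brick $B_4$ is the case $d_1=d_2=d_3=\tau=0$. It is dual to a triangular prism
cut into three tetrahedra, with top and bottom identified. Adding flips, we get
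\begin{equation}\label{e:pants}
c(X)\leqslant c_3(X)\leqslant\kappa(X):=3+d_1+d_2+d_3+\tau .
\end{equation}
We shall prove that equality holds.

\paragraph{Surfaces modulo two}
Let $\psi$ be one of the seven non-zero classes in $H^1(X;\Z_2)$. On each torus
where $\psi\neq0$, it vanishes on exactly one slope $\theta_i^\psi$ of $\theta_i$.
Let $\chi_-(\psi)$ be the least value of $-\chi$ on a properly embedded surface,
not necessarily orientable and without sphere components, whose boundary consists
of one curve of each of these slopes.

\begin{lemma}\label{l:norm}
$\sum_\psi\chi_-(\psi)\geqslant2\kappa(X)-3$.
\end{lemma}

\begin{proof}
The slopes in a given class modulo $2$ are the vertices of a tree, two of them
being adjacent when their intersection number is $2$; compare~\cite{BW}. Indeed, a
slope with positive even denominator has exactly one neighbour whose denominator
is not larger, and that denominator is smaller. This also shows that the distance
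$\delta$ in the tree is at most half the intersection number. An edge of the tree
crosses just one Farey edge, whose ends lie in the other two classes. So a path of
slopes with odd denominators can leave an interval $(j,j+1)$ only through an
endpoint. Each flip moves one slope of a marking along an edge of its tree, and
along a shortest sequence of flips no slope returns. So $d(\theta,\theta')$ is the
sum of the distances in the three trees.

Take a surface realizing $\chi_-(\psi)$. Compress and boundary-compress it as long
as possible, discarding closed components. On an incompressible surface, each
boundary compression raises $\chi$ by $1$ and moves one boundary slope along an
edge of its tree. The final surface is vertical or horizontal: this follows by
cutting $X$ along two vertical annuli, and holds for one-sided surfaces too since
$X$ has boundary and no exceptional fibres (see~\cite{Ra}).

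Three classes have $\psi(h)=0$. For each of them the surface misses one torus, so
it ends up vertical. Hence $\chi_-(\psi)\geqslant\sum\delta(\theta_i^\psi,\infty)$,
the sum being over the other two tori.

Four classes have $\psi(h)=1$. Let $k_i^\psi$ be the element of $\{k_i,k_i+1\}$
congruent to $\psi(x_i)$, and put
$$y(\psi)=1+\sum_i\delta(\theta_i^\psi,k_i^\psi)+\tfrac12\Big|\sum_ik_i^\psi\Big| .$$
The last terms add up to $2\tau+1$ over the four classes. So the four numbers
$y(\psi)$ and the three previous bounds add up to $2\kappa(X)-1$. It remains to
show that $\chi_-(\psi)\geqslant y(\psi)$, except for at most one class, for which
$\chi_-(\psi)\geqslant y(\psi)-2$.

The final surface is horizontal, of odd degree $D$, with boundary slopes
$r_i=a_i/D$ satisfying $\sum a_i=0$. Thus
$\chi_-(\psi)\geqslant D+\sum\delta(\theta_i^\psi,r_i)$. Let $j_i$ be the integer
congruent to $a_i$ with $|r_i-j_i|<1$, and put $u_i=a_i-Dj_i$. We have
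$$\delta(r_i,j_i)\leqslant\tfrac12|u_i|,\qquad
1+\sum_i\delta(\theta_i^\psi,j_i)+\tfrac12\Big|\sum_ij_i\Big|\geqslant y(\psi).$$
Since $|u_i|<D$ and $\sum u_i=-D\sum j_i$, the even number $\sum j_i$ is $0$ or
$\pm2$. If it is $0$, then $\frac12\sum|u_i|=\max|u_i|\leqslant D-1$, and the
triangle inequality gives $\chi_-(\psi)\geqslant y(\psi)$.

Otherwise the $u_i$ are non-zero and of the same sign, and $\frac12\sum|u_i|=D$.
The triangle inequality gives $\chi_-(\psi)\geqslant y(\psi)-2$. This improves by
at least $2$ if, for some $i$, the path from $r_i$ to $\theta_i^\psi$ passes
through $j_i$. If it does so for no $i$, then $r_i\in(k_i,k_i+1)$ for all $i$. In
that case either $\sum k_i=-1$ and $j_i=k_i+1$ for all $i$, or $\sum k_i=-2$ and
$j_i=k_i$ for all $i$. This determines $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pants}]
By Theorem~\ref{t:tori} every integer is well-behaved on tori in the sense
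of~\cite{MP}. Since $X$ is irreducible and atoroidal, \cite[Proposition 4.6]{MP}
says that $c(X)$ is realized by assembling one brick $B$ with copies of $B_2$ and
$B_3$. If $c(B)\leqslant3$ then $B=B_4$. The copies of $B_3$ then join a marking
with $d_1=d_2=d_3=\tau=0$ to the given one, so $c(X)=\kappa(X)$.

Suppose then that $c(B)\geqslant4$ and, for a contradiction, that
$n=c(X)<\kappa(X)$. Let $P$ be the minimal skeleton given by the assembling. Apart
from the tetrahedra of $B$, it has layered collars of $\partial X$ and layered
solid tori, which we call \emph{tails}.

We need two properties of the skeleton of $B$. First, it has no loop and no
tetrahedron joined twice to the same boundary torus, since Corollary~\ref{c:cuts}
would give a sharp splitting of $B$. Second, by~\cite[Theorem 2.3]{MP}, each
boundary torus has two \emph{distinguished} tetrahedra, both incident to its three
edges, and all the distinguished tetrahedra are distinct.

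Label the edges by their classes in $H_1(X;\Z_2)=\Z_2^3$, and define phases,
trivial edges and types as in Section~\ref{s:knots}. Trivial edges are interior
and miss the collars. A tetrahedron is \emph{odd} if its four phases have non-zero
sum. This means that it has type $211$ or $31$, or that it is \emph{full}, in the
sense that its labels span $\Z_2^3$. Let $n_f$ be the number of full tetrahedra.

\emph{Claim 1. We have $n_f\geqslant3$. Each plane of $\Z_2^3$ is spanned by the
labels of an even number of triangles of full tetrahedra.}

Any other tetrahedron, and any boundary torus, has an even number of triangles
spanning a given plane. This proves the second assertion. The four triangles of a
full tetrahedron span four different planes, so $n_f\neq1$, and it suffices to
show that $n_f$ is odd.

Glue our tetrahedra, along the boundary triangles, to those of the prism and flips
used for~\eqref{e:pants}, exactly three of which are full. We get an oriented
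$3$-cycle with a $\Z_2^3$-valued cocycle $(\psi_1,\psi_2,\psi_3)$. Subdivide it
barycentrically, giving each barycentre the phase of a chosen vertex of its
simplex. By Sperner's lemma the parity of the number of full tetrahedra is
unchanged. Expanding a determinant, this parity is the value on the cycle of the
sum of the six cup products of $\psi_1,\psi_2,\psi_3$ in all possible orders. The
six products are cohomologous, so $n_f+3$ is even.

\emph{The canonical surfaces.} The faces of $P$ on whose labels $\psi$ is non-zero
form a surface $S_\psi$ with boundary the $\theta_i^\psi$. It has no sphere
components, because the complement of $P$ is connected. If it passes through
$n_\triangle$ vertices with three faces and $n_\square$ with four, then
$$-\chi(S_\psi)=n_\square+\tfrac12n_\triangle+\#\{\text{boundary curves}\}-\#\{\text{faces}\}.$$
Each non-trivial face lies in four of the surfaces, each odd tetrahedron is
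counted by $n_\triangle$ in four of them, and there are $18$ boundary curves in
all. Since $P$ has $n+4$ faces, we get
\begin{equation}\label{e:sum}
-\sum_\psi\chi(S_\psi)=2n+2-n_f-n_{211}-n_{31}-\sum_{e\text{ trivial}}(\deg e-4).
\end{equation}

\emph{Claim 2. We have $n_f=3$, and there are no degenerate tetrahedra.}

By Lemma~\ref{l:degree}, an edge of degree three lies in a tail with at least two
tetrahedra, and each tail has at most one. We transfer its term $-1$ in the last
sum to another trivial edge of that tail. If the core of the tail has label zero,
we choose the edge of winding number one, whose degree is at least six. If the
core has label $x\neq0$, we choose the only trivial boundary edge, which occurs an
odd number of times in the tail.

An edge receiving $j\geqslant2$ transfers has degree at least $3j\geqslant4+j$,
because of the distinguished tetrahedra. So the only negative terms left are equal
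to $-1$, and they belong to edges of degree four which occur once in a tail with
$x\neq0$ and three times in $B$. Call these edges \emph{bad}. By the first
property of $B$, the four tetrahedra around a bad edge are distinct. Giving phase
$0$ to its ends, the phases around it are $x,x,y,z$, where the first two belong to
the tetrahedron in the tail.

Suppose that $y=z=x$. Then the dual face is a compressing disc for the four
surfaces with $\psi(x)=1$. Its boundary is crossed once by the curve formed by the
last double arc of the tail, and this curve misses the other bad faces. So
disjoint discs of this kind can be compressed simultaneously without creating
spheres. Each of them meets at most three others, so we can use a quarter of them.
Each one used raises $\sum\chi(S_\psi)$ by $8$, which more than compensates for all
the bad edges of this kind.

For any other bad edge, at least two of its three tetrahedra in $B$ are odd. So
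one of the distinguished tetrahedra of its tail has type $211$ or $31$, and we
assign one such tetrahedron to the edge. Let $n'$ be the number of unassigned
tetrahedra of these two types. By~\eqref{e:sum} and Lemma~\ref{l:norm},
$$2n-1\leqslant2\kappa(X)-3\leqslant2n+2-n_f-n' .$$
Hence $n_f=3$ and $n'=0$.

If there is a degenerate tetrahedron, then there is one of type $211$, because $G$
is connected and the boundary triangles are non-degenerate. It is assigned to its
only trivial edge, which is therefore bad. If $x,y,z$ are distinct, then both
distinguished tetrahedra of the tail are odd, and one of them is unassigned.
Otherwise $x,y,z$ take exactly two values, both non-zero. Then two tetrahedra of
type $211$ surround the edge, and again one is unassigned. This proves the claim.

\emph{Conclusion.} In a tetrahedron which is not full, all four triangles now span
the same plane. So each component of the complement in $G$ of the three full nodes
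is associated with one plane. By Claim 1 it is attached to the full nodes by
exactly two half-arcs. It contains at most one boundary torus, since the three
tori give different planes.

If such a component contains a tetrahedron, Corollary~\ref{c:cuts} cuts it off by
a torus whose homology has image of rank two in $\Z_2^3$. This torus is
incompressible, hence parallel to the boundary, and the component lies in the
collar. So $P$ splits into skeleta of marked collars and a skeleton with three
vertices of a marked $D_2\times S^1$. The latter manifold is $B_4$, by the first
paragraph of the proof. Theorem~\ref{t:tori} now gives $n\geqslant\kappa(X)$, a
contradiction.
\end{proof}

\section{Complexity of closed Seifert manifolds}\label{s:closed}

Fix $\varepsilon>0$. Let $M$ satisfy the conditions of Theorem~\ref{t:criterion},
with $A$ large enough that $\ell\geqslant5$ and $c(M)\geqslant4$. We write $O(1)$
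for quantities bounded in terms of $\varepsilon$ only. Take a minimal spine of
$M$, with $n\leqslant\kappa(M)$ vertices, and a generator $\varphi$ of
$H^1(M;\Z_\ell)$.

The manifold $M$ is irreducible, it is not a lens space, and every torus in it is
compressible. So a torus on which $\varphi$ is non-zero bounds a solid torus. If
such a torus comes from a $2$-cut, the solid torus is layered, by
Corollary~\ref{c:cuts} and Theorem~\ref{t:tori}.

\paragraph{Bounding the error term}

\begin{lemma}\label{l:bounded}
$n_g+n_d+\beta=O(1)$.
\end{lemma}

\begin{proof}
Since $t\leqslant1/\varepsilon$, Propositions~\ref{p:lower} and~\ref{p:upper} reduce
us to showing that there are $O(1)$ small islands. We may assume that there are at
least two islands. By Lemma~\ref{l:sphere}, the frontier of a small island $C$
then consists of one or two tori, and by Lemma~\ref{l:cap} each of them bounds a
solid torus.

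For at most one $C$ do these solid tori all lie on the side away from $C$. Indeed,
two such islands would give solid tori $U,U'$ with $M=U\cup U'$ and
$\partial U'\subset U$. The torus $\partial U'$ does not lie in a ball, so it would
bound a solid torus in $U$, and $M$ would be a lens space.

Any other small island $C$ lies in a solid torus $U$ bounded by a component of
$\Sigma_C$. We show that the number $|C|$ of its tetrahedra satisfies
$\ell\leqslant3^{|C|+2}$. By condition (c), this completes the proof.

Suppose that $\Sigma_C$ is connected. The slope $\gamma$ of Lemma~\ref{l:cap} is
not the meridian of $U$, by minimality. Both slopes are killed by $\varphi$, so
their intersection number is a non-zero multiple of $\ell$. Filling $U$ along
$\gamma$ gives a lens space whose homology has order at least $\ell$, and whose
complexity is at most $|C|+1$. Its homology has a presentation with at most
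$|C|+2$ generators and relations of length three, so the order is at most
$3^{|C|+2}$.

Suppose that $\Sigma_C$ is disconnected. Then $U$ is layered, and $C$ is a sequence
of $|C|$ flips between two markings, each containing a slope killed by $\varphi$.
The markings in between contain no such slope, so the two slopes are different.
Their intersection number is a multiple of $\ell$, and it is at most $2^{|C|}$.
\end{proof}

\paragraph{Structure of minimal triangulations}
We now call \emph{tails} the maximal layered solid tori of the triangulation. They
have no tetrahedron in common, since $M$ is not a lens space. They have no
triangle in common either, by Corollary~\ref{c:cuts}.

\begin{prop}\label{p:structure}
The cores of the tails are part of a link in $M$ whose exterior belongs to a finite
list depending only on $\varepsilon$. On each boundary torus of a manifold in the
list one can fix a slope so that the meridians of the other components of the link
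have intersection number one with the fixed slopes.
\end{prop}

\begin{proof}
Delete each tail from $G$ and join its two boundary arcs. Let $G'$ be the resulting
graph, let $n'$ be its number of nodes, and let $k$ be the number of tails.

If $n'>1$, no pair of twins of a parallelogram $T$ forms a loop in $G'$. Otherwise
the other two triangles of $T$ would be a $2$-cut of $G$, one side of which is a
layered solid torus; but both sides contain a node of $G'$.

Consider the subgraph of $\mathcal L$ formed by the pieces and parallelograms of
$G'$. By Lemma~\ref{l:bounded} its first Betti number and its number of components
are $O(1)$. All but $O(1)$ of its vertices are circles passing only through
parallelograms, and we have just seen that these have valence at least two. So all
but $O(1)$ of its edges lie on $O(1)$ paths through such circles of valence exactly
two. In other words, after setting aside $O(1)$ nodes, $G'$ consists of $O(1)$
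disjoint paths of double arcs, each double arc being a pair of twins at both ends.

Next we bound $k$. A tail has one interior edge fewer than it has tetrahedra, so
$n'+1+k$ edges meet the tetrahedra of $G'$. Only $O(1)$ of them meet a node that
was set aside. The face dual to any other edge gives a closed walk in one of the
paths. This walk changes direction at least twice, and where it does so the edge is
a diagonal. Each parallelogram has two diagonals. Therefore
$n'+1+k\leqslant n'+O(1)$, and $k=O(1)$.

Setting aside also the nodes adjacent to tails, we are left with $O(1)$ rows. By
Lemmas~\ref{l:row} and~\ref{l:degree}, each is a sequence of flips in which no
flip undoes the previous one. Between two consecutive flips, call \emph{pivot} the
edge which is neither just created nor about to be removed.

If the pivot changes along a row, then there is a layer whose three edges are all
created or removed within the row. Its two triangles then form an integral
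$2$-cycle, hence a $2$-cut. One side of this cut is a layered solid torus
containing a node of $G'$, which is impossible.

So the pivot is constant. The layers are then annuli with a common boundary, formed
by the two copies of the pivot, and each flip changes the triangulation of the
annulus by a Dehn twist. Shorten each long row to five tetrahedra. The original row
is recovered by cutting along a middle annulus and regluing with a power of a Dehn
twist. This is a surgery on the core of the annulus, along a slope which meets the
slope of the annulus once.

After shortening the rows and removing the tails we have a skeleton with $O(1)$
vertices, and there are finitely many of these. Drilling out the cores of the
annuli gives the required list.
\end{proof}

\paragraph{Locating the exceptional fibres}
The length of the continued fraction of $p/q$ is comparable to the distance from
$\infty$ to $q/p$ in the Farey graph.

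\begin{lemma}\label{l:far}
Let $M_j$ be a sequence of manifolds as in~\eqref{e:M}, with non-zero Euler number,
in which the lengths of all three continued fractions tend to infinity. Let
$L_j\subset M_j$ be links whose exteriors are identified with a fixed manifold $X$.
Call a component \emph{far} if its meridians tend to infinity in the Farey graph of
the corresponding torus of $\partial X$. Then, after passing to a subsequence,
three far components form a link with exterior $D_2\times S^1$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. We use induction on the number of components, and
then on the number of tori in the JSJ decomposition. The links are not empty, since
the $M_j$ are not all the same.

If $X$ is reducible, an essential sphere bounds a ball in $M_j$, and we delete the
components in this ball. If the meridian of a component is constant, we delete that
component. In both cases the new exterior is fixed and induction applies.

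So we may assume that $X$ is irreducible and that the meridians of each component
are pairwise distinct. Note that $X$ is not a solid torus. For large $j$ the
hyperbolic pieces of $X$ stay hyperbolic after filling, and the fibrations of the
Seifert pieces extend over the fillings.

If $X$ has only one piece, it is therefore Seifert. Its own exceptional fibres are
fixed. By uniqueness of the Seifert invariants, the three exceptional fibres of
$M_j$ are far components of $L_j$, and we are done.

Otherwise the JSJ tori compress in $M_j$, so some Seifert piece $Z$ becomes a solid
torus after filling. Replace the components of $L_j$ in this solid torus, of which
there is at least one, by its core. The new exterior is the closure of
$X\setminus Z$, and induction applies. If the new core is far, then it is an
exceptional fibre of the filling of $Z$ whose continued fraction has length tending
to infinity. It is then one of the old components, and that component is far.
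\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Suppose that for some $\varepsilon$ there are counterexamples $M_j$ with
$A\to\infty$. Take minimal spines and the links of Proposition~\ref{p:structure}.
After passing to a subsequence, the exteriors are the same. Only cores of tails can
be far. By Lemma~\ref{l:far}, some $M_j$ has three tails whose complement is a
marked $X=D_2\times S^1$. Let $n_1,n_2,n_3$ be their numbers of tetrahedra. By
Theorem~\ref{t:pants},
$$c(M_j)\geqslant c(X)+n_1+n_2+n_3=c_3(X)+n_1+n_2+n_3\geqslant c_3(M_j)=\kappa(M_j),$$
a contradiction.
\end{proof}

\section{Counting Seifert manifolds}\label{s:count}

\paragraph{A random model}
There are $2^{a-1}$ coprime pairs $p>q>0$ with $|p,q|=a$. For a uniformly chosen
one, the vector $(q,p-q)$ is obtained from $(1,1)$ by applying $a-1$ independent
random matrices, each equal to
$U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ or
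$V=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.

The terms of the continued fraction correspond to the runs of equal letters. So,
with probability tending to $1$, there are at least $a/3$ terms and $p$ is
exponentially large in $a$. The last $k$ letters place $q/p$ in one of $2^k$
equally likely Farey intervals. Hence the probability that $q/p$ lies in a given
short interval is uniformly small when $a$ is large.

\begin{lemma}\label{l:mix}
There is $\rho<1$ such that, for every primitive integral linear form $\lambda$ and
every $m\geqslant1$, the probability that $m$ divides $\lambda(p,q)$ is at most
$1/m+\rho^{\,a-2}$.
\end{lemma}

\begin{proof}
The condition singles out one point of $\mathbb P^1(\Z/m)$, a set with at least $m$
elements. It suffices to show that two steps of the random walk contract the
functions of mean zero on this set, in the $L^2$ norm, by a factor smaller than $1$
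and independent of $m$.

A unit vector which is hardly contracted is almost invariant under $VU^{-1}$ and
$U(VU^{-1})U^{-1}$. These are the rotations of two adjacent Farey triangles, so
they generate the subgroup of index two of $\mathrm{PSL}_2(\Z)$. This subgroup is
transitive on $\mathbb P^1(\Z/m)$, because $U$ lies outside it and fixes a point.
By Selberg's theorem it has a uniform spectral gap on congruence quotients
(see~\cite[Chapter 4]{Lu}). So a unit vector of mean zero cannot be almost
invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:density}]
For large $n$, a manifold determines its parameters~\eqref{e:M} up to the order of
the fibres~\cite[Proposition 1.1]{MP}. So we may choose the ordered parameters
uniformly. For a given $t$ there are $\binom{n-t-2}{2}2^{n-t-4}$ choices, and all
triples $a_i=|p_i,q_i|$ with sum $n-t-1$ are equally likely.

Discarding an event of arbitrarily small probability, we may assume that $t$ is
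bounded and that $a_i\geqslant\delta n$ for some $\delta>0$. We fix $t$ and the
$a_i$; the three pairs are then independent. By the remarks above, if $\varepsilon$
is small and $n$ is large, conditions (a) and (b) hold outside an event of
arbitrarily small probability. We may also assume that $p_1\geqslant2^{\delta'n}$,
where $\delta'>0$ depends only on $\delta$. It remains to check (c). Put
$y=2^{\varepsilon n}$ and
$$\Delta=e(M)\,p_1p_2p_3=q_1p_2p_3+p_1q_2p_3+p_1p_2q_3+t\,p_1p_2p_3 .$$

Fix the second and third pairs. Then $\Delta=g\,\lambda(p_1,q_1)$, where $\lambda$
is a primitive form and $g$ divides $p_2p_3$. Outside the events already discarded,
$|\lambda|\geqslant|e(M)|\,p_1\geqslant\varepsilon2^{\delta'n}$. Let $\lambda_y$ be
the largest divisor of $\lambda(p_1,q_1)$ with no prime factor above $y$, or $1$ if
$\lambda(p_1,q_1)=0$. By Lemma~\ref{l:mix}, the expected value of $\log\lambda_y$ is
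at most
$$\sum_{\substack{\ell\leqslant y\\ \ell\text{ prime}}}\ \sum_{k\leqslant O(n)}
\big(\ell^{-k}+\rho^{\,\delta n-2}\big)\log\ell\ \leqslant\ C\varepsilon n ,$$
with an absolute constant $C$, provided that $\varepsilon$ is small in terms of
$\delta$ and that $n$ is large. By Markov's inequality, $\Delta$ has a prime divisor
$\ell>y$ outside an event of probability at most a constant times
$\varepsilon/\delta'$.

Now fix instead the first pair. At most $n^2$ primes $\ell>y$ divide an element of
$E(p_1,q_1)$. Take one of them, and view $\Delta$ as a linear form in $(p_2,q_2)$.
If $\ell$ divides both its coefficients, then it divides $p_3$. So, by
Lemma~\ref{l:mix} applied first to the third pair and then to the second, $\ell$
divides $\Delta$ with probability at most $2(1/y+\rho^{\,\delta n-2})$. The sum over
all these primes tends to $0$. The same holds for the other two pairs.

Hence (a), (b) and (c) all hold outside an event of arbitrarily small probability,
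and Theorem~\ref{t:criterion} applies. Since $c\leqslant c_9\leqslant c_3=\kappa$,
the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} G.~E.~Bredon, J.~W.~Wood, \emph{Non-orientable surfaces in orientable
3-manifolds}, Invent. Math. \textbf{7} (1969), 83--110.

\bibitem{Gr} J.~E.~Greene, \emph{Lattices, graphs, and Conway mutation}, Invent.
Math. \textbf{192} (2013), 717--750.

\bibitem{Ho} W.~Hobkirk, \emph{$\Z_p$-folded surfaces and the $\Z_p$-Thurston norm},
arXiv:2610.09422.

\bibitem{HS} W.~Hobkirk, J.~Spreer, \emph{The complexity of $L(3n,1)$},
arXiv:2611.41185.

\bibitem{Ja} A.~Jackson, \emph{Minimal triangulation size of Seifert fibered spaces
with boundary}, arXiv:2301.02085.

\bibitem{JRST} W.~Jaco, J.~H.~Rubinstein, J.~Spreer, S.~Tillmann,
\emph{$\Z_2$-Thurston norm and complexity of 3-manifolds, II}, Algebr. Geom. Topol.
\textbf{20} (2020), 503--529.

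\bibitem{JRT1} W.~Jaco, J.~H.~Rubinstein, S.~Tillmann, \emph{Minimal triangulations
for an infinite family of lens spaces}, J. Topol. \textbf{2} (2009), 157--180.

\bibitem{JRT2} W.~Jaco, J.~H.~Rubinstein, S.~Tillmann, \emph{$\Z_2$-Thurston norm and
complexity of 3-manifolds}, Math. Ann. \textbf{356} (2013), 1--22.

\bibitem{LP} M.~Lackenby, J.~S.~Purcell, \emph{The triangulation complexity of
elliptic and sol 3-manifolds}, arXiv:2212.04683.

\bibitem{LEC} A.~Lempel, S.~Even, I.~Cederbaum, \emph{An algorithm for planarity
testing of graphs}, in: Theory of Graphs (Rome, 1966), Gordon and Breach, 1967,
215--232.

\bibitem{Lu} A.~Lubotzky, \emph{Discrete groups, expanding graphs and invariant
measures}, Birkh\"auser, 1994.

\bibitem{MP9} B.~Martelli, C.~Petronio, \emph{Three-manifolds having complexity at
most 9}, Experiment. Math. \textbf{10} (2001), 207--236.

\bibitem{MP} B.~Martelli, C.~Petronio, \emph{Complexity of geometric
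three-manifolds}, Geom. Dedicata \textbf{108} (2004), 15--69. Statements are
numbered as in arXiv:math/0303249.

\bibitem{Mat} S.~V.~Matveev, \emph{Complexity theory of three-dimensional
manifolds}, Acta Appl. Math. \textbf{19} (1990), 101--130.

\bibitem{NW1} Y.~Ni, Z.~Wu, \emph{Heegaard Floer correction terms and rational genus
bounds}, Adv. Math. \textbf{267} (2014), 360--380.

\bibitem{NW2} Y.~Ni, Z.~Wu, \emph{Correction terms, $\Z_2$-Thurston norm, and
triangulations}, arXiv:1410.5342.

\bibitem{OS} P.~Ozsv\'ath, Z.~Szab\'o, \emph{On the Floer homology of plumbed
three-manifolds}, Geom. Topol. \textbf{7} (2003), 185--224.

\bibitem{Ra} R.~Rannard, \emph{Incompressible surfaces in Seifert fibered spaces},
Topology Appl. \textbf{72} (1996), 19--30.

\bibitem{Tu} V.~Turaev, \emph{A function on the homology of 3-manifolds}, Algebr.
Geom. Topol. \textbf{7} (2007), 135--156.

\end{thebibliography}

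\end{document}
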